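\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Mbar}{\overline{M}}

\numberwithin{equation}{section}

\begin{document}
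\title{Hodge cycles on Kuga--Sato varieties of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hodge and Tate conjectures for every fibre power of the universal abelian surface over a Siegel modular threefold of any level, and for its smooth toroidal compactifications. In fact, every class of type $(p,p)$ is a complex linear combination of algebraic cycles. We deduce the Tate conjecture in characteristic zero for the moduli spaces $\Mbar_{2,n}$ for all $n$, and the Hodge conjecture for these spaces in codimension at most $11$.
\end{abstract}

In \cite{A2}, Arapura reduced the Hodge conjecture for a fibered variety $F:V\to Y$ to a question about each step of the Leray filtration: are the Hodge cycles in $H^i(Y,R^{2p-i}F_*\Q)$ algebraic? He applied this to fibre powers of certain elliptic surfaces, and recovered Gordon's theorem \cite{gordon} on Kuga--Sato varieties over modular curves. Earlier \cite{A1}, he had treated the universal genus two curve with level structure, which is a fourfold over a Siegel modular threefold. These proofs succeed because the critical step of the filtration carries no Hodge cycles at all. For higher fibre powers over a Siegel threefold this is no longer so. The groups with $i=2$ contain $(p,p)$ classes attached to Saito--Kurokawa lifts, and cycles have to be found for them. Cheng \cite{cheng} determined where $(p,p)$ classes can occur. For a few small levels, he proved the Hodge conjecture for two fivefolds, the universal abelian surface and the fibre square of the universal curve.

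In this article, we settle the problem for all levels and all powers. Let $\cA\to Y$ be the universal abelian surface over a Siegel modular threefold, and let $X$ be a smooth projective toroidal compactification of $\cA\times_Y\ldots\times_Y\cA$. Our main result, theorem \ref{thm:main}, is that
$$H^{p,p}(X)\text{ is spanned by algebraic cycles, for every }p.$$
This implies both the Hodge and the Tate conjectures for $X$. The case $X=\overline Y$ is due to Weissauer \cite{W1}. In the proof, Leray degree $0$ is handled by invariant theory, degrees $1$ and $3$ contribute nothing, and the degrees above $3$ follow from the hard Lefschetz theorem. In degree $2$, the cycles are products of divisors on the fibres over Humbert surfaces, where the Picard number of the abelian surface jumps.

The fact that these cycles suffice is proposition \ref{prop:humbert}. Its proof follows the strategy of Bergeron, Millson and Moeglin \cite{bmm}: the classes are shown to be theta lifts, and then theta lifts of the cocycle of Funke and Millson \cite{fm}. Bergeron, Li, Millson and Moeglin \cite{blmm} carried this out for noncompact quotients by congruence subgroups of orthogonal groups. They treat constant coefficients, and remark that their method extends to local systems. We need local systems, and also congruence subgroups of the spin group $Sp_4$, so we give a direct proof. Special cycles with coefficients were combined with the Leray spectral sequence, for families of hyperk\"ahler manifolds, by Bergeron and Li \cite{bl}.

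In the last section, we turn to moduli of curves. Theorem \ref{thm:curves} gives the Hodge conjecture for $M_{2,n}$, and the Tate conjecture for $\Mbar_{2,n}$, for all $n$ and in all degrees. It also gives the Hodge conjecture for $\Mbar_{2,n}$ in codimension at most $11$, and in all degrees when $n\le 20$. For $n<20$ these statements follow from the theorem of Petersen \cite{petersen} that the even cohomology is tautological. On $\Mbar_{2,20}$ there are nontautological cycles of codimension $11$ \cite{gp}, and Payne's survey \cite{payne} records no case where the Hodge conjecture is known for a group $H^k(\Mbar_{g,n})$ containing such cycles. We do not prove the Hodge conjecture for $\Mbar_{2,n}$ in the remaining degrees. We only reduce it to a question about the periods of elliptic cusp forms of level one.

\section{Maximal varieties and the Leray filtration}

Let $Z$ be a complex algebraic variety, possibly singular or reducible. We write $H_k(Z)$ for its rational Borel--Moore homology. This is a mixed Hodge structure with weights $\ge -k$. Therefore
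$$P_p(Z)=W_0\big(H_{2p}(Z)(-p)\big)$$
is a polarizable Hodge structure of weight zero. It contains the classes of $p$ dimensional cycles. When $Z$ is smooth of dimension $p+q$, it can be identified with $W_{2q}H^{2q}(Z,\Q)(q)$.

Whenever we speak of Tate cycles, a prime $\ell$ is fixed, and the varieties and maps involved are defined over a number field. Then $P_p(Z)\otimes\Q_\ell$ is a Galois module, and a Tate cycle is a vector fixed by an open subgroup. We consider three conditions on $Z$.
\begin{enumerate}
\item[(M$_p$)] Algebraic cycles span the $(0,0)$ part of $P_p(Z)\otimes \C$.
\item[(H$_p$)] Algebraic cycles span the space of Hodge cycles in $P_p(Z)$.
\item[(T$_p$)] Algebraic cycles span the space of Tate cycles in $P_p(Z)\otimes\Q_\ell$.
\end{enumerate}
For reasons of weight, all Hodge and Tate cycles of $H_{2p}(Z)(-p)$ lie in the part of weight zero. So the last two conditions are the Hodge and Tate conjectures in Jannsen's form \cite[\S 7]{jannsen}, and they are the usual conjectures when $Z$ is smooth and projective. We call $Z$ \emph{maximal} if (M$_p$) holds for all $p$. The formal properties below are of the same kind as those in \cite[\S 7]{jannsen} and \cite[\S 1]{A2}.

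\begin{lemma}\label{lemma:P}
\mbox{}
\begin{enumerate}
\item If $Z'\subset Z$ is closed with complement $U$, there is an exact sequence
$$P_p(Z')\to P_p(Z)\to P_p(U)\to 0$$
\item If $Z_1\to Z$ is proper and surjective, then $P_p(Z_1)\to P_p(Z)$ is surjective.
\item Let $\phi:P_p(Z_1)\to P_p(Z_2)$ be a proper pushforward, or the restriction to an open set. Any $(0,0)$ class, Hodge cycle or Tate cycle in the image of $\phi$ is the image of a class of the same kind.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the exact functor $W_{-2p}$ to the localization sequence, and use $W_{-2p}H_{2p-1}(Z')=0$. For (2), by (1) and noetherian induction, we can replace $Z$ by any nonempty open subset. So we can assume that $Z_1$ has a closed subvariety which is finite \'etale and surjective over $Z$. Then the claim is clear.

For (3), let $\tilde Z$ be a desingularization of a projective compactification of a Chow cover of $Z_1$. By (1) and (2), we have a surjection $\rho:P_p(\tilde Z)\to P_p(Z_1)$. Let $N=\ker(\phi\circ\rho)$. An ample class on $\tilde Z$ determines a polarization of $P_p(\tilde Z)$, and this is nondegenerate on the sub Hodge structure $N$. After tensoring with $\Q_\ell$, both $N$ and the polarization are preserved by an open subgroup of the Galois group. Therefore $N^\perp$ maps isomorphically to the image of $\phi$, as a Hodge structure and as a module over this subgroup.
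\end{proof}

\begin{prop}\label{prop:strata}
Fix one of the conditions {\rm (M$_p$), (H$_p$), (T$_p$)}.
\begin{enumerate}
\item If it holds for a closed subset of $Z$ and for its complement, then it holds for $Z$.
\item If it holds for $Z$, then it holds for any open subset of $Z$, and for the image of $Z$ under any proper morphism.
\item If it holds for $Z$, then it holds, with $p+r$ in place of $p$, for any rank $r$ vector bundle and any $\mathbb{G}_m^r$-torsor over $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), take a class on $Z$ of the given kind. Its restriction to the open set is a combination of cycles. After subtracting their closures, the class comes from the closed set. By lemma \ref{lemma:P}, it comes from a class of the same kind, which is algebraic. Statement (2) is immediate from the same lemma. For a vector bundle, (3) is homotopy invariance. A $\mathbb{G}_m^r$-torsor is open in a sum of $r$ line bundles.
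\end{proof}

\begin{lemma}\label{lemma:tate}
A maximal variety satisfies the Hodge conjecture. If it is smooth and defined over a number field, then it also satisfies the Tate conjecture.
\end{lemma}

\begin{proof}
The first statement is clear. For the second we use a standard argument, cf.\ \cite{tate}, \cite[\S 1]{A2}. Let $\overline Z$ be a smooth projective compactification whose boundary has smooth components $D_i$. By lemma \ref{lemma:P}, $P_p(Z)$ is dual to the kernel of
$$H^{2p}(\overline Z,\Q)(p)\to\bigoplus_i H^{2p}(D_i,\Q)(p)$$
The Hodge--Tate decomposition \cite{faltings} is functorial. So the Hodge--Tate weight $0$ occurs in $P_p(Z)\otimes\Q_\ell$ with multiplicity $h=\dim P_p(Z)^{0,0}$. The space of Tate cycles therefore has dimension at most $h$. By maximality, cycles over $\C$ span a subspace of dimension $h$, and they can be specialized to cycles over $\overline\Q$ with the same classes.
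\end{proof}

Now let $F:V\to Y$ be an abelian scheme over a smooth quasiprojective variety. Multiplication by $2$ acts on $R^jF_*\Q$ by $2^j$. So the Leray filtration is split by the eigenspaces of $[2]^*$, and
\begin{equation}\label{eq:leray}
H^k(V,\Q)=\bigoplus_{i+j=k}H^i(Y,R^jF_*\Q)
\end{equation}
as mixed Hodge structures. If $\W$ is a summand of $R^jF_*\Q$, we say that a class in $H^i(Y,\W)$ is algebraic if it is the class of a rational cycle on $V$ under this identification. All of the cycles in higher codimension that we need will come from the next lemma.

\begin{lemma}\label{lemma:gysin}
Let $\nu:D\to Y$ be a proper morphism from a smooth connected variety, and let $c=\dim Y-\dim D$. Let $H$ be the Zariski closure of the monodromy group of $\nu^*R^1F_*\C$ at a point of $D$. Suppose that
\begin{enumerate}
\item[(a)] $H$ is a product of symplectic groups, and the fibre of $\nu^*R^1F_*\C$ is a direct sum of standard representations of the factors;
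\item[(b)] $H$ contains the circle group which defines the Hodge structure on this fibre.
\end{enumerate}
Then for every $j$, the image of the Gysin map
$$\nu_*:H^0(D,\nu^*R^jF_*\Q)\to H^{2c}(Y,R^jF_*\Q)$$
consists of algebraic classes.
\end{lemma}

\begin{proof}
Let $V_D=V\times_YD$. By (a) and the first fundamental theorem for the symplectic group \cite[appendix F]{fh}, the $H$-invariant tensors are spanned by permutations of products of invariants of degree two. Since $R^jF_*\Q=\wedge^jR^1F_*\Q$, it follows that the algebra $\bigoplus_jH^0(D,\nu^*R^jF_*\Q)$ is generated by its part with $j=2$. This part is a pure sub Hodge structure of $H^2(V_D,\Q)$ of weight two \cite[\S 4.1]{deligneH}, and it has type $(1,1)$ by (b). The Lefschetz $(1,1)$ theorem, applied on a smooth compactification of $V_D$, shows that it is spanned by divisors. Hence the whole algebra is algebraic on $V_D$. Pushforward along the proper map $V_D\to V$ preserves algebraic classes. It commutes with $[2]^*$, and it induces $\nu_*$ on the summands of \eqref{eq:leray}.
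\end{proof}

\begin{rmk}
Hypothesis {\rm (a)} is essential. If $SL_2^d$ acts on the tensor product of its $d$ standard representations, the invariants in the fourth tensor power have dimension $2^d$. Products of quadratic invariants span at most three dimensions. So \cite[lemma 3.1]{A2} is not correct as stated when $d\ge2$. We make no use of that section of \cite{A2}, and we claim nothing about the families over Shimura curves considered there.
\end{rmk}

As an illustration, we obtain the form of Gordon's theorem \cite{gordon} that will be needed at the boundary. Let $\E\to Y_1$ be the universal elliptic curve over the connected modular curve of full level $N\ge 3$. Let $\LL$ denote its first direct image, and $\E^n$ its $n$th fibre power.

\begin{cor}\label{cor:genus1}
The variety $\E^n$ is maximal.
\end{cor}

\begin{proof}
In \eqref{eq:leray}, the terms with $i=0$ are algebraic by lemma \ref{lemma:gysin} with $D=Y_1$. The terms with $i=2$ vanish because $Y_1$ is affine. The terms with $i=1$ are sums of Tate twists of $H^1(Y_1,S^k\LL)$. By the Eichler--Shimura isomorphism, the lowest weight part of this group has only the types $(k+1,0)$ and $(0,k+1)$.
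\end{proof}

\section{Fibre powers of the universal abelian surface}

We start by fixing the set up. Let $\Gamma\subset Sp_4(\Q)$ be a neat arithmetic subgroup, $\HH_2$ the Siegel upper half space, and $Y=\Gamma\backslash\HH_2$. The choice of a $\Gamma$-stable lattice in $\Q^4$ gives a universal abelian surface $f:\cA\to Y$. We do not assume that the polarization is principal. For $n\ge 0$, let
$$F:\cA^n=\cA\times_Y\ldots\times_Y\cA\to Y$$
be the $n$th fibre power. It is a connected mixed Shimura variety of dimension $2n+3$. By a toroidal compactification of $\cA^n$, we mean one attached to a complete admissible cone decomposition as in \cite{pink}. Smooth projective ones exist, and they are defined over number fields \cite[chap 9, 12]{pink}.

\begin{thm}\label{thm:main}
For every $\Gamma$ and every $n$, the variety $\cA^n$ and its toroidal compactifications are maximal. In particular, if $X$ is a smooth projective toroidal compactification, then $H^{p,p}(X)$ is spanned by algebraic cycles for all $p$. The Hodge and Tate conjectures hold for $\cA^n$ and for $X$.
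\end{thm}

The proof will be given after a series of lemmas. Until then, we assume that $\Gamma=\Gamma(N)$ is a principal congruence subgroup with $N\ge3$, and that the lattice is $\Z^4$. We write $Y(N)$ for $Y$ when the level needs to be shown.

Let $\V=R^1f_*\Q$. For $a\ge b\ge0$, the irreducible representation of $Sp_4$ with highest weight $(a,b)$ defines a variation of Hodge structure $\V_{a,b}\subset\V^{\otimes(a+b)}$ of weight $a+b$. By decomposing representations of $GSp_4$, we see that $R^jF_*\Q=\wedge^j(\V^{\oplus n})$ is a sum of Tate twists of the $\V_{a,b}$. Denote the part of lowest weight by
$$\bar H^i(Y,\V_{a,b})=W_{i+a+b}H^i(Y,\V_{a,b})$$
Let $\lambda\in H^2(Y,\Q)$ be the restriction of an ample class on the Baily--Borel compactification $Y^*$.

\begin{lemma}\label{lemma:L2}
\mbox{}
\begin{enumerate}
\item $\bar H^i(Y,\V_{a,b})\otimes\C$ is the image of the $L^2$ cohomology $H^i_{(2)}(Y,\V_{a,b}\otimes \C)$.
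\item $\bar H^1(Y,\V_{a,b})=0$.
\item Cup product $\lambda^k:\bar H^{3-k}(Y,\V_{a,b})\to\bar H^{3+k}(Y,\V_{a,b})$ is surjective for $k\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Peters and Saito \cite{ps}, $\bar H^i$ is the image of the intersection cohomology group $IH^i(Y^*,\V_{a,b})$. So (3) follows from the hard Lefschetz theorem \cite{bbd}, as in \cite[\S 1]{A2}. Statement (1) follows from Zucker's conjecture, proved in \cite{looijenga, ss}. The $L^2$ cohomology is the relative Lie algebra cohomology of the discrete spectrum \cite{bc}. No irreducible unitary representation of $Sp_4(\R)$ has cohomology in degree one, with any finite dimensional coefficients \cite{vz}. This gives (2).
\end{proof}

\begin{lemma}\label{lemma:types}
Suppose that $i\le3$ and that $\bar H^i(Y,\V_{a,b})$ has a nonzero component of type $(p,p)$. Then either $i=a=b=0$, or $i=2$ and $a=b$.
\end{lemma}

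\begin{proof}
The case $i=0$ is clear, and $i=1$ is excluded by lemma \ref{lemma:L2}. By Faltings and Chai \cite[chap VI, thm 5.5]{fc}, $Gr^p_FH^i(Y,\V_{a,b}\otimes \C)$ vanishes unless
$$p\in\{0,\ b+1,\ a+2,\ a+b+3\}$$
We must also have $2p=i+a+b$. For $i=2$ or $3$, this rules out the first and last values. The value $p=b+1$ requires $a-b=2-i$, and the value $p=a+2$ requires $a-b=i-4$. Since $a\ge b$, only $i=2$ and $a=b$ remains.
\end{proof}

We now describe the cycles for the remaining case. Let $T\subset\wedge^2\Q^4$ be the five dimensional primitive part. It carries an invariant quadratic form, which we normalize to have signature $(3,2)$. This identifies $Sp_4$ with $Spin(T)$, $PGSp_4$ with $SO(T)$, and $\HH_2$ with the space of negative planes in $T_\R$. The representation with highest weight $(a,a)$ is the space $E_a\subset S^aT$ of harmonic tensors. It is self dual.

Let $x\in T$ satisfy $(x,x)>0$. The planes orthogonal to $x$ form a subdomain $\HH_x\subset \HH_2$, which is a product of two half planes. If $\Gamma_x\subset\Gamma$ is the stabilizer of $x$, we get a Humbert surface
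$$\nu_x:D_x=\Gamma_x\backslash\HH_x\to Y$$
The surface $D_x$ is smooth and $\nu_x$ is a finite morphism. The harmonic projection of $x^a$ is a flat section $x^{[a]}$ of $\nu_x^*\V_{a,a}$. We call
$$\nu_{x*}(x^{[a]})\in H^2(Y,\V_{a,a})$$
a \emph{Humbert class}, and we let $B(Y)$ denote the complex span of these classes. Under a covering $Y(N')\to Y(N)$, pullback and trace both carry Humbert classes to sums of Humbert classes. Therefore a class lies in $B(Y(N))$ if and only if its pullback lies in $B(Y(N'))$.

\begin{prop}\label{prop:humbert}
If $a\ge1$, then $\bar H^2(Y,\V_{a,a})\subseteq B(Y)$.
\end{prop}

To prove this, we fix $a\ge1$ and recall some representation theory. Choose an orthogonal basis $e_1,\ldots,e_5$ of $T_\R$ with $(e_i,e_i)=1$ for $i\le3$, and $(e_i,e_i)=-1$ for $i=4,5$. Let $T_+$ and $T_-$ be the complex spans of these two groups of vectors. The corresponding maximal compact subgroup $K\subset Sp_4(\R)$ is a double cover of $SO(3)\times SO(2)$. The complexified Lie algebra is $\fg=\mathfrak k\oplus\fp$, with $\fp=T_+\otimes T_-$. Let $\kappa$ be the irreducible representation of $K$ on harmonic tensors of degree $a+2$ in $T_+$.

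By Vogan and Zuckerman \cite{vz}, there is exactly one irreducible unitary representation $\pi_a$ of $Sp_4(\R)$ with $H^2(\fg,K;\pi_a\otimes E_a)\ne0$. It is the module $A_{\mathfrak q}$ with Levi subgroup $U(1,1)$, and it is not tempered. It contains $\kappa$ with multiplicity one, and
\begin{equation}\label{eq:VZ}
H^2(\fg,K;\pi_a\otimes E_a)=\Hom_K(\wedge^2\fp\otimes E_a,\pi_a)
\end{equation}
is one dimensional.

The threefold $Y$ is a connected component of a Shimura variety for $GSp_4$. So by \cite{bc}, $H^2_{(2)}(Y,\V_{a,a}\otimes\C)$ is spanned by the harmonic forms obtained from elements of
\begin{equation}\label{eq:harm}
\Hom_K(\wedge^2\fp\otimes E_a,\pi)
\end{equation}
by restricting functions to $Sp_4(\R)$. Here $\pi=\pi_\infty\otimes\pi_f$ runs over the irreducible spaces of automorphic forms in
$$L^2\big(GSp_4(\Q)\R_{>0}\backslash GSp_4(\A)\big)$$
such that $\pi_\infty|_{Sp_4(\R)}$ contains $\pi_a$. By its uniqueness, $\pi_a$ is stable under conjugation by $GSp_4(\R)$. As $\R^\times Sp_4(\R)$ has index two in this group, the restriction of $\pi_\infty$ is equal to $\pi_a$. Note that twisting $\pi$ by a character of the similitude factor does not change the functions on $Sp_4(\R)$.

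Let $\omega$ be the Weil representation of the metaplectic group $Mp_2(\A)$ on the Schwartz space $\mathcal S(T_\A)$, for the standard additive character. Given $\phi\in \mathcal S(T_\A)$ and a genuine cusp form $u$ on $Mp_2(\A)$, the theta lift is the function on $SO(T)(\A)$ given by
\begin{equation}\label{eq:theta}
\theta(\phi,u)(g)=\int_{SL_2(\Q)\backslash Mp_2(\A)}\ \sum_{x\in T}(\omega(g')\phi)(g^{-1}x)\,\overline{u(g')}\,dg'
\end{equation}

\begin{lemma}\label{lemma:SK}
Let $\pi$ be as above. After a twist, $\pi$ has trivial central character, and it is the space of theta lifts of an irreducible genuine cuspidal representation $\sigma$ of $Mp_2(\A)$.
\end{lemma}

\begin{proof}
We use Arthur's classification of the discrete spectrum of $GSp_4$, in the form proved by Gee and Ta\"ibi \cite[rmk 6.1.4, thm 7.4.1]{gt}. If $\chi$ is the central character of $\pi$, then $\pi$ lies in the packet of a parameter of one of the six shapes
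$$\mu_4,\qquad \mu_2\boxplus\mu_2',\qquad \mu_2[2],\qquad \mu_2\boxplus\eta[2],\qquad \eta[2]\boxplus\eta'[2],\qquad \eta[4]$$
Here $\mu_m,\mu_m'$ are unitary cuspidal representations of $GL_m(\A)$, and $\eta,\eta'$ are Hecke characters with square $\chi$. The infinitesimal character of $\pi_\infty$ is that of $E_a$. In the four dimensional representation of the dual group, it has eigenvalues
\begin{equation}\label{eq:inf}
\pm\left(a+\tfrac32\right),\quad \pm\tfrac12
\end{equation}
For the third, fifth and sixth shapes, every eigenvalue is at distance $1$ from another one. This fails for $a+\frac32$, because $a\ge1$.

For the first two shapes, the archimedean parameter is a sum of parameters of generic unitary representations of general linear groups. By \cite{vogan}, it is a sum of terms $\rho\otimes|\cdot|^s$, with $\rho$ irreducible and bounded, $s$ real and $|s|<\frac12$. Each term accounts for one or two of the numbers \eqref{eq:inf}, and $s$ is their average. Thus $s\in\frac12\Z$, which forces $s=0$. Then $\pi_\infty$ is tempered, which is a contradiction.

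So $\pi$ has the fourth, or Saito--Kurokawa, shape. After twisting by $\eta^{-1}$, it becomes a representation of $PGSp_4(\A)=SO(T)(\A)$ with parameter $\mu\boxplus1[2]$, where $\mu$ is cuspidal on $PGL_2(\A)$. The part of the discrete spectrum with this parameter is multiplicity free, and each irreducible summand is the theta lift of a cuspidal representation in Waldspurger's near equivalence class for $\mu$. This is due to Piatetski-Shapiro \cite{piatetski} for cusp forms. For the whole discrete spectrum see Gan \cite{gan}, and also \cite[\S 6]{blmm}.
\end{proof}

Let $\cF\subset\mathcal S(T_\R)$ be the space of polynomial multiples of the Gaussian for our basis. The Fock model \cite[appendix]{fm} identifies it with $\C[z_1,\ldots,z_5]$, with $K$ acting linearly on the variables. Set
$$r_+=z_1^2+z_2^2+z_3^2,\qquad r_-=z_4^2+z_5^2$$
and let $\Delta_\pm$ be the corresponding Laplacians. The raising and lowering operators in the complexified Lie algebra $\mathfrak{sl}_2$ of $Mp_2(\R)$ act by
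\begin{equation}\label{eq:RL}
c_1r_++c_2\Delta_-,\qquad c_3r_-+c_4\Delta_+
\end{equation}
for nonzero constants $c_i$. Let $\cH\cong\kappa$ be the space of harmonic polynomials of degree $a+2$ in $z_1,z_2,z_3$.

Funke and Millson \cite[\S 5, \S 6]{fm} constructed a cocycle
$$\varphi\in\Hom_K(\wedge^2\fp\otimes E_a,\cF)$$
which they denote by $\varphi_{2,[a]}$. Up to a nonzero constant, it is the harmonic projection, in the last factor, of
\begin{equation}\label{eq:FM}
\sum z_{\alpha_1}z_{\alpha_2}z_{\beta_1}\cdots z_{\beta_a}\otimes(\xi_{\alpha_14}\wedge\xi_{\alpha_25})\otimes(e_{\beta_1}\otimes\ldots\otimes e_{\beta_a})
\end{equation}
All indices run from $1$ to $3$, and $\xi_{\alpha m}$ is the basis of $\fp^*$ dual to $e_\alpha\otimes e_m$. Given a Schwartz function $\phi_f$ on the finite adelic points of $T$, and a vector $u\in\sigma$, we write $\theta(\varphi\otimes\phi_f,u)$ for the element $w\mapsto\theta(\varphi(w)\otimes\phi_f,u)$ of \eqref{eq:harm}.

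\begin{lemma}\label{lemma:fock}
With $\pi$ and $\sigma$ as in lemma \ref{lemma:SK}, the elements $\theta(\varphi\otimes\phi_f,u)$ span the space \eqref{eq:harm}.
\end{lemma}

\begin{proof}
The $\kappa$-isotypic part of $\cF$ is $\cH\cdot\C[r_+,r_-]$. By \eqref{eq:RL}, multiplication by $r_+$ or $r_-$ agrees with an element of $\mathfrak{sl}_2$ up to terms of lower degree. So by induction on the degree, this isotypic part is generated by $\cH$ as an $\mathfrak{sl}_2$-module. (This is a special case of Howe's theory of harmonics \cite{howe}.)

The space $\pi$ is spanned by the functions $\theta(\phi_\infty\otimes\phi_f,u)$ with $\phi_\infty\in\cF$, and the lift is $K$-equivariant in $\phi_\infty$. Invariance of the measure in \eqref{eq:theta} gives
$$\theta(\omega(\zeta)\phi,u)=-\theta(\phi,\zeta u)$$
for $\zeta\in\mathfrak{sl}_2(\R)$. Therefore the $\kappa$-isotypic part of $\pi$ is spanned by the functions $\theta(h\otimes\phi_f,u)$ with $h\in\cH$. In other words, the maps $h\mapsto\theta(h\otimes\phi_f,u)$ span $\Hom_K(\cH,\pi)$.

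Let $v=\sum v_\alpha e_\alpha\in T_+$ be a nonzero isotropic vector. Then $v^a\in E_a\otimes\C$, and
$$w=\big((v\otimes e_4)\wedge(v\otimes e_5)\big)\otimes v^a$$
is a highest weight vector for $SO(3)$ of weight $a+2$, which is fixed by $SO(2)$. So it generates a copy $\kappa_0$ of $\kappa$ in $\wedge^2\fp\otimes E_a$. By \eqref{eq:FM}, $\varphi(w)$ is a nonzero multiple of $(\sum v_\alpha z_\alpha)^{a+2}\in\cH$. Hence $\varphi$ maps $\kappa_0$ isomorphically onto $\cH$. It follows that the restrictions of the elements $\theta(\varphi\otimes\phi_f,u)$ to $\kappa_0$ span $\Hom_K(\kappa_0,\pi)$.

Finally, restriction from \eqref{eq:VZ} to $\Hom_K(\kappa_0,\pi_a)$ is a surjection between one dimensional spaces. Tensoring with $\pi_f$ shows that restriction from \eqref{eq:harm} to $\Hom_K(\kappa_0,\pi)$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:humbert}]
By lemmas \ref{lemma:L2}, \ref{lemma:SK} and \ref{lemma:fock}, it suffices to treat the class of a form $\theta(\varphi\otimes\phi_f,u)$. We are free to increase the level, so we may assume that $\phi_f$ is $\Gamma$-invariant. For $g'\in Mp_2(\A)$, the theta series
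$$\Theta(g')=\sum_{x\in T}\big(\omega(g')(\varphi\otimes\phi_f)\big)(x)$$
is then a closed $2$-form on $Y$ with values in $\V_{a,a}\otimes\C$. Our form is the integral of $\Theta(g')\overline{u(g')}$.

Suppose first that $\phi_f$ is the characteristic function of a coset of a lattice, and that $g'\in Mp_2(\R)$ carries $i$ to the point $t$ of the upper half plane. The main theorem of Funke and Millson \cite[thm 1.1]{fm} says that at a sufficiently high level, the cohomology class of $\Theta(g')$ is, up to an automorphy factor,
$$\sum_{\beta>0}C_\beta\, e^{2\pi i\beta t}$$
Here $C_\beta$ is a finite sum of Humbert classes of vectors with $(x,x)=2\beta$. There is no constant term because $a\ge1$. The finite part of a general $g'$ merely changes $\phi_f$, and any $\phi_f$ is a linear combination of characteristic functions of cosets. Therefore $[\Theta(g')]\in B(Y)$ for all $g'\in Mp_2(\A)$.

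Now let $\gamma$ be a closed compactly supported $4$-form with values in $\V_{a,a}\otimes \C$, whose class is orthogonal to $B(Y)$. The cusp form $u$ decreases rapidly, while $\Theta(g')$ has moderate growth, uniformly on the support of $\gamma$. So by Fubini's theorem,
$$\int_Y\theta(\varphi\otimes\phi_f,u)\wedge\gamma=\int\Big(\int_Y\Theta(g')\wedge\gamma\Big)\overline{u(g')}\,dg'=0$$
By Poincar\'e duality, the class of $\theta(\varphi\otimes\phi_f,u)$ lies in $B(Y)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
We begin with $\cA^n$. Any arithmetic subgroup contains some $\Gamma(N)$ by \cite{bms}, and a change of lattice changes $\cA$ by an isogeny. So by proposition \ref{prop:strata}, we may assume that $Y=Y(N)$ and that the lattice is $\Z^4$. Let $\W$ be a summand of $R^jF_*\Q$ which is a Tate twist of $\V_{a,b}$. By \eqref{eq:leray}, we have to show that the $(p,p)$ part of $\bar H^i(Y,\W)$ is spanned by algebraic classes.

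Cup product with $\lambda$ preserves algebraic classes, and it is a morphism of Hodge structures of type $(1,1)$. So by lemma \ref{lemma:L2}, we may assume that $i\le3$. Lemma \ref{lemma:types} leaves three cases.

If $i=0$, the classes are algebraic by lemma \ref{lemma:gysin} with $D=Y$ and $H=Sp_4$.

If $i=2$ and $a=b=0$, then $\W$ is generated by a section $w$, which is algebraic by the first case, and $H^2(Y,\W)=H^2(Y,\Q)\cup w$. The $(1,1)$ part of $W_2H^2(Y,\C)$ is spanned by divisors, by the theorem of Weissauer \cite{W1}; see also \cite{hh}.

Suppose that $i=2$ and $a=b\ge1$. By proposition \ref{prop:humbert}, $\bar H^2(Y,\W)$ lies in the span of the images of the Gysin maps
$$H^0(D_x,\nu_x^*R^jF_*\Q)\to H^2(Y,R^jF_*\Q)$$
So it remains to check that $D_x$ satisfies the hypotheses of lemma \ref{lemma:gysin}. The stabilizer of $x$ in $Sp_4$ is $H=Spin(x^\perp)$, and its group of real points is $SL_2(\R)\times SL_2(\R)$. The arithmetic subgroup $\Gamma_x$ is Zariski dense in $H$ by Borel's density theorem. The standard representation of $Sp_4$ restricts to the sum of the two half spin representations, and these are the standard representations of the two factors. This proves (a). At a point of $\HH_x$, the circle group rotates the corresponding negative plane and fixes its orthogonal complement, which contains $x$. This proves (b). Therefore $\cA^n$ is maximal.

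Next let $X$ be a toroidal compactification, for any $\Gamma$. By \cite[7.17]{pink}, $X-\cA^n$ has a finite stratification by finite quotients of mixed Shimura varieties. Each of these is obtained from a rational boundary component by dividing by a part of the unipotent subgroup of weight $-2$. For the boundary components attached to the Siegel parabolic, the pure quotient is zero dimensional and there is no part of weight $-1$. For those attached to the Klingen parabolic, the pure quotient is a modular curve. The part of weight $-1$ is then a sum of $n+1$ standard representations of $GL_2$, one from the Heisenberg group and one from each factor $\cA$. It follows that each connected stratum is the image, under a finite morphism, of a torus torsor over either a point or $\E^{n+1}$, for a suitable level. Corollary \ref{cor:genus1} and proposition \ref{prop:strata} show that the strata are maximal, and therefore that $X$ is maximal. The remaining statements follow from lemma \ref{lemma:tate}.
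\end{proof}

We give two corollaries. The first shows that the theorem covers all abelian schemes over $Y$ without an isotrivial factor.

\begin{cor}
Let $g:\cB\to Y$ be an abelian scheme such that $R^1g_*\Q$ has no nonzero section over any finite \'etale cover of $Y$. Then $\cB$ is maximal. In particular, it satisfies the Hodge conjecture.
\end{cor}

\begin{proof}
By proposition \ref{prop:strata}, we may pass to a finite cover. Then the monodromy comes from an algebraic representation of $Sp_4$ \cite[\S 16]{bms}. By the theorem of the fixed part,
$$R^1g_*\Q=\bigoplus\V_{a,b}\otimes H_{a,b}$$
for constant Hodge structures $H_{a,b}$. The types $(a+b,0)$ and $(0,a+b)$ both occur in $\V_{a,b}$. Hence $H_{a,b}=0$ for $a+b>1$, and $H_{1,0}$ has type $(0,0)$. By assumption $H_{0,0}=0$. Therefore $\cB$ is isogenous to some $\cA^n$ \cite[4.4.3]{deligneH}.
\end{proof}

\begin{cor}\label{cor:birational}
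The Hodge conjecture holds in codimension two for any smooth projective variety $X'$ birational to $\cA^n$. When $n=1$, it holds for $X'$ in all codimensions.
\end{cor}

\begin{proof}
Let $d=\dim X'$, and let $U$ be a common dense open subset of $X'$ and $\cA^n$. Condition (H$_{d-2}$) holds for $U$ by the theorem. It holds for a desingularization of $X'-U$ by the Lefschetz $(1,1)$ theorem, since its components have dimension less than $d$. Now apply proposition \ref{prop:strata}. When $d=5$, the other codimensions follow from the Lefschetz $(1,1)$ and hard Lefschetz theorems.
\end{proof}

\section{Moduli of curves of genus two}

Let $M_{g,n}\subset\Mbar_{g,n}$ be the coarse moduli spaces of smooth and of stable pointed curves. They have quotient singularities, so their rational Borel--Moore homology can be identified with their cohomology. Fix $N\ge3$, and let $G=SL_2(\Z/N)$, which acts on $\E\to Y_1$. For $k\ge0$, set
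$$\sS_{k+2}=\big(W_{k+1}H^1(Y_1,S^k\LL)\big)^G$$
This is the Hodge structure, and the Galois representation, attached to the cusp forms of weight $k+2$ and level one \cite{deligneM}. It is zero when $k$ is odd or $k<10$. Let $\mathbb T_{k+2}\subset\End(\sS_{k+2})$ be the $\Q$-span of the Hecke operators.

\begin{thm}\label{thm:curves}
Let $n\ge0$.
\begin{enumerate}
\item $M_{2,n}$ is maximal, and it satisfies the Hodge and Tate conjectures.
\item The Tate conjecture holds for $\Mbar_{2,n}$ over any number field.
\item The Hodge conjecture holds for $\Mbar_{2,n}$ for cycles of codimension at most $11$, and for cycles of dimension at most $11$. In particular, it holds in all degrees when $n\le20$.
\item The Hodge conjecture holds for $\Mbar_{2,n}$ in all degrees, provided that every endomorphism of the Hodge structure $\sS_{k+2}$ lies in $\mathbb T_{k+2}$ for all $k\le n/2$.
\end{enumerate}
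\end{thm}

We first treat the strata. By the Torelli theorem, the moduli space of smooth genus two curves with level $N$ structure is an open subset $U\subset Y(N)$. Let $\cC^n\to U$ be the $n$th fibre power of the universal curve.

\begin{lemma}\label{lemma:curve}
The variety $\cC^n$ is maximal.
\end{lemma}

\begin{proof}
On each fibre $C$, consider the map $C\to J(C)$ which sends $y$ to the class of $2y-K_C$. It is surjective on rational cohomology. These maps define a morphism $\iota:\cC^n\to\cA^n|_U$ which is surjective on the cohomology of the fibres. The resulting surjections of local systems split, by semisimplicity of monodromy, and both Leray spectral sequences degenerate. Therefore $\iota^*$ is surjective on cohomology. By strictness, it is surjective on the $(p,p)$ part of $W_{2p}H^{2p}$. Since $\iota^*$ preserves algebraic classes, the lemma follows from theorem \ref{thm:main} and proposition \ref{prop:strata}.
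\end{proof}

The proof of corollary \ref{cor:birational} now shows that the Hodge conjecture holds for every smooth projective model of $\cC$ or $\cC^2$, at every level.

\begin{lemma}\label{lemma:product}
Let $Z=M_{1,r+1}\times M_{1,s+1}$. The Tate conjecture holds for $Z$. The Hodge conjecture holds for $Z$ in codimension at most $10$. It holds in all codimensions if the endomorphism algebra of the Hodge structure $\sS_{k+2}$ equals $\mathbb T_{k+2}$ for all $k\le\min(r,s)$.
\end{lemma}

\begin{proof}
The variety $Z$ is open in the quotient of $\E^r\times\E^s$ by $G\times G$. So it is enough to consider invariant classes of lowest weight and even degree on the abelian scheme $\E^r\times\E^s\to Y_1\times Y_1$. Its direct images are sums of Tate twists of $S^k\LL\boxtimes S^l\LL$, with $k\le r$ and $l\le s$. The classes of Leray degree $0$ are algebraic by lemma \ref{lemma:gysin}. The element $-1$ of each factor $G$ shows that invariant classes occur only when $k$ and $l$ are even. So there are none of even total degree in Leray degree $1$. What remains is a sum of Tate twists of
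\begin{equation}\label{eq:SS}
\sS_{k+2}\otimes\sS_{l+2}
\end{equation}
These occur in degrees at least $k+l+2\ge22$. This proves the statement about codimension at most $10$.

By the Hodge and Hodge--Tate numbers, \eqref{eq:SS} has no Hodge or Tate cycles unless $k=l$. In that case, Poincar\'e duality identifies it with $\End(\sS_{k+2})(-k-1)$. We claim that $\mathbb T_{k+2}$ consists of algebraic classes. Let $\nu:D\to Y_1\times Y_1$ be the smooth, possibly disconnected, curve which parameterizes isogenies of degree $m$ between two curves with arbitrary level structures. The universal isogeny gives a flat section of $\nu^*(S^k\LL\boxtimes S^k\LL)$. Its Gysin image is a nonzero multiple of the Hecke operator $T_m$. On each component of $D$, the monodromy is Zariski dense in $SL_2$, and the first direct image is a sum of standard representations. So the claim follows from lemma \ref{lemma:gysin}. This proves the last statement.

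For the Tate conjecture, we have to show that the commutant of any open subgroup of the Galois group in $\sS_{k+2}\otimes\overline\Q_\ell$ is $\mathbb T_{k+2}\otimes\overline\Q_\ell$. This space is the sum of the representations $\rho_h$ attached to the normalized eigenforms $h$ of level one and weight $k+2$. These forms do not have complex multiplication, so each $\rho_h$ is irreducible on every open subgroup \cite[\S 4]{ribet}. If $\rho_h$ and $\rho_{h'}$ are isomorphic on an open subgroup, then by Schur's lemma they differ by a character $\chi$ of finite order. By strong multiplicity one, the same is true of the corresponding automorphic representations. Both are unramified at every prime, so $\chi$ is unramified at every prime, and hence trivial. Thus $h=h'$. The commutant is therefore a product of copies of $\overline\Q_\ell$, one for each $h$, as required.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:curves}]
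The complement of the diagonals in $\cC^n$ is finite and surjective over $M_{2,n}$. So (1) follows from lemmas \ref{lemma:curve} and \ref{lemma:tate} and proposition \ref{prop:strata}. In the same way, corollary \ref{cor:genus1} shows that $M_{1,r}$ satisfies both conjectures.

Stratify $\Mbar_{2,n}$ by dual graphs. Each stratum is a finite quotient of a product $Z\times Z_0$. Here $Z_0$ is a product of spaces $M_{0,m}$, and therefore open in an affine space. The factor $Z$ is a point, or $M_{1,r}$, or $M_{2,r}$, or $M_{1,r+1}\times M_{1,s+1}$. In the last case the graph is a tree, so that $r+s\le n$, and the stratum has codimension at least one. Proposition \ref{prop:strata} and lemma \ref{lemma:product} now give (2) and (4).

A cycle of codimension at most $11$ in $\Mbar_{2,n}$ which is supported on a stratum of the last kind has codimension at most $10$ in that stratum. So the same argument proves the Hodge conjecture in codimension at most $11$. The case of dimension at most $11$ follows from the hard Lefschetz theorem. When $n\le20$, we have $\dim\Mbar_{2,n}=n+3\le23$, and these two ranges cover all degrees.
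\end{proof}

\begin{rmk}
The hypothesis in {\rm (4)} is a transcendence statement, and we are not able to prove it. Its first case says that the two dimensional Hodge structure $\sS_{12}$, attached to Ramanujan's form $\Delta$, does not have complex multiplication. No such question arises in theorem \ref{thm:main}, because the boundary of a toroidal compactification involves only one modular curve at a time.
\end{rmk}

\end{document}
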